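# Residually finite groups with a single twisted conjugacy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a countable group embeds in a finitely generated residually finite group having an automorphism with exactly one twisted conjugacy class if and only if it is residually (finite soluble). This disproves Conjecture (R) of Fel'shtyn and Troitsky. It also disproves the weaker conjecture that finitely generated residually finite non-amenable groups have property $R_\infty$. A second construction disproves the twisted Burnside–Frobenius conjecture for finitely generated residually finite groups. The Gauss congruences predicted by that conjecture nevertheless hold for all such groups.

## 1. Introduction

Let $\varphi$ be an automorphism of a group $G$. Its *twisted conjugacy classes* are the classes of the relation $g\sim x^{-1}g\varphi(x)$, and their number is the *Reidemeister number* $R(\varphi)$. The group has *property $R_\infty$* if $R(\varphi)=\infty$ for every $\varphi$. Three conjectures concern a finitely generated residually finite group $G$.

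* **(R)** If $G$ does not have $R_\infty$, then $G$ is virtually soluble (Fel'shtyn–Troitsky [FT15]).
* **(NA)** If $G$ is non-amenable, then $G$ has $R_\infty$ (see Soroko–Vaskou [SV, §6]).
* **(TBFT$_f$)** If $R(\varphi)<\infty$, then $R(\varphi)$ is the number of equivalence classes of finite-dimensional irreducible unitary representations $\rho$ with $\rho\circ\varphi\cong\rho$. This is the finite-dimensional form of a conjecture of Fel'shtyn and Hill; see [T16, T25].

### Previous results

Following work of Jabara [Ja], Troitsky proved (R) for groups of finite upper rank [T25] and for certain automorphisms of wreath products [T23]. Many families of non-amenable groups are known to satisfy (NA); see the 2026 account in [DLS, §1.1], where it is recorded as a conjecture. As noted in [SV], all known finitely generated residually finite groups without $R_\infty$ were virtually soluble.

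TBFT$_f$ holds for polycyclic-by-finite groups [FT07] and for residually finite groups of finite Prüfer rank [T25]. It fails for some *infinitely generated* residually finite groups [T16].

Proofs of (NA) and TBFT$_f$ were announced in the preprint [FT12], but the later literature treats both as open. Our results show that neither statement holds.

### New results

**Theorem A.** *Let $H$ be a countable group.*

1. *$H$ embeds in a finitely generated residually finite group having an automorphism $\Phi$ with $R(\Phi)=1$ if and only if $H$ is residually (finite soluble).*
2. *$H$ embeds in a finitely generated residually finite group without property $R_\infty$ if and only if $H$ is virtually residually (finite soluble).*

Taking $H$ free of rank two shows that **(R) and (NA) are false**. Finitely generated linear groups are virtually residually finite $p$-groups for some prime $p$, so part 2 applies to all of them, for instance to $\mathrm{SL}_3(\mathbb Z)$.

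**Theorem B.** *There are a finitely generated residually finite soluble group $G$, of derived length at most $3$, and an automorphism $\Phi$ with $R(\Phi)=2$, such that $\Phi$ has Reidemeister number $1$ on every finite quotient by a $\Phi$-invariant normal subgroup. Consequently **TBFT$_f$ is false**.*

The following weaker statements do hold.

**Theorem C.** *Let $\varphi$ be an automorphism of a finitely generated group $G$.*

1. *If $R(\varphi)<\infty$, then $G$ has a subgroup of finite index all of whose finite quotients are soluble. If $R(\varphi)=1$, then $G$ itself is such a subgroup.*
2. *If $G$ is residually finite and $R(\varphi^n)<\infty$, then $\sum_{d\mid n}\mu(d)R(\varphi^{n/d})\equiv0\pmod n$.*

Part 1 follows quickly from a theorem of Guralnick and Navarro and gives the "only if" statements in Theorem A. It is the only place where the classification of finite simple groups enters. The congruences in part 2 were previously derived from twisted Burnside–Frobenius theorems, for example for polycyclic-by-finite groups [FT07].

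We make no claim about the three conjectures restricted to finitely presented groups.

### Method and credit

Our constructions share the theme of small centralisers with the method used by Brescia, Di Siena, Ingrosso and Trombetti to compute pseudocentres [BDIT, Chapters 3, 5, 8]. They manufacture elements with very small centralisers, either by prescribing coordinates in a wreath product or by using the Fibonacci matrix. In the other direction, they use commutators with a translation to force the derived subgroup of a base group into a normal closure.

Here the relevant centraliser is that of the element $t$ of $G\rtimes_\varphi\langle t\rangle$. For finite $G$, we have $R(\varphi)=1$ exactly when $t$ is self-centralising. For Theorem A we start from finite groups with this property. We then prescribe the coordinates of one element of a wreath product so that the equations $x^{-1}\varphi(x)=u$ are solved by words *independent of the finite group*. Theorem B combines the Fibonacci automorphism with a similar commutator argument. No theorem of [BDIT] is assumed.

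Encoding countably many elements in one function goes back to Neumann and Neumann [NN], and to Wilson [Wi] for residually finite groups. Taking subgroups of products of finite groups modulo the direct sum goes back to B. H. Neumann. The automorphisms in Lemma 2.4 are modelled on those of lamplighter groups [GW].

We use two classical facts about restricted regular wreath products. An extension of a group $J$ by a finite group $S$ embeds in $J\wr S$ (Kaloujnine–Krasner). If $A$ and $W$ are residually finite and $A$ is abelian, then $A\wr W$ is residually finite [Gr].

## 2. Reductions

Write $L(x)=L_\varphi(x)=x^{-1}\varphi(x)$ and $\iota_g(x)=gxg^{-1}$. The map $L$ is surjective if and only if $R(\varphi)=1$. It is injective if and only if $\varphi$ has no non-trivial fixed point. Call $\varphi$ *regular* if $L$ is bijective. On a finite group the three conditions are equivalent, and they pass to invariant subgroups.

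**Lemma 2.1.** *Let $J$ be a $\varphi$-invariant normal subgroup of $G$, and let $\bar\varphi$ be the induced automorphism of $G/J$.*

(a) *$R(\iota_g\varphi)=R(\varphi)$ for all $g\in G$, and $R(\bar\varphi)\le R(\varphi)$.*

(b) *If every coset of $J$ contains an element $g$ with $R(\iota_g\varphi|_J)=1$, then $R(\varphi)=R(\bar\varphi)$.*

(c) *If $\bar\varphi$ is regular, then $R(\varphi)=R(\varphi|_J)$.*

*Proof.* (a) Right multiplication by $g$ takes $\iota_g\varphi$-classes to $\varphi$-classes. The projection to $G/J$ takes classes onto classes.

(b) The hypothesis says that $Jg=\{x^{-1}g\varphi(x):x\in J\}$. So every class is a union of cosets of $J$.

(c) Every class meets $J$. If $g$ and $x^{-1}g\varphi(x)$ both lie in $J$, then $xJ$ is fixed by $\bar\varphi$, so $x\in J$. ∎

**Lemma 2.2.** *Let $B_n$ $(n\ge1)$ be finite groups with regular automorphisms $\varphi_n$. Let $K\le\prod B_n$ be invariant under $\varphi=(\varphi_n)$ and its inverse, and put $K_0=K\cap\bigoplus B_n$. Then $R(\varphi|_{K_0})=1$, and $\varphi$ has the same Reidemeister number on $K$ and on $K/K_0$.*

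*Proof.* Let $g\in K$. By Lemma 2.1(a), $\iota_g\varphi$ is regular on every $B_n$. It is therefore regular on the finite invariant subgroups $K\cap(B_1\times\dots\times B_n)$, whose union is $K_0$. Apply Lemma 2.1(b). ∎

Next we turn a group that is finitely generated under a group of operators into a finitely generated group. Suppose that $W$ acts on $K$ by automorphisms commuting with $\varphi\in\operatorname{Aut}K$. Suppose also that $\psi\in\operatorname{Aut}W$ and $\psi^N=1$. Let $w\in W$ act on coordinate $j$ of $K^N$ as $\psi^{-j}(w)$, for $0\le j<N$. Put

$$G=K^N\rtimes W,\qquad \Phi(k_0,\dots,k_{N-1})=(\varphi(k_{N-1}),k_0,\dots,k_{N-2}),\qquad \Phi|_W=\psi. \tag{1}$$

Then $\Phi(w\cdot k)=\psi(w)\cdot\Phi(k)$ for $k\in K^N$, so $\Phi\in\operatorname{Aut}G$.

**Lemma 2.3.** *In this situation $R(\Phi|_{K^N})=R(\varphi)$. Moreover:*

(a) *if $\psi$ is regular, then $R(\Phi)=R(\varphi)$;*

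(b) *if $W$ is finite, $\psi=\mathrm{id}$, $N=|W|$ and $R(\varphi)=1$, then $R(\Phi)$ is the number of conjugacy classes of $W$.*

*Proof.* Twisted conjugation by $(x_j)\in K^N$ replaces the product $k=k_{N-1}\cdots k_0$ by $x_{N-1}^{-1}k\varphi(x_{N-1})$. Each tuple is equivalent to $(k,1,\dots,1)$. Twisted conjugation by $(x,\dots,x)$ takes this tuple to $(x^{-1}k\varphi(x),1,\dots,1)$. This proves the first assertion, and (a) follows from Lemma 2.1(c).

For (b), let $w\in W$. The automorphism $(k_j)\mapsto(w^j\cdot k_j)$ conjugates $\iota_w\Phi|_{K^N}$ to $\Phi|_{K^N}$, because $w^N=1$. So Lemma 2.1(b) applies. ∎

Put $E_0=1$ and $E_{k+1}=\mathbb Z\wr E_k$.

**Lemma 2.4.** *Let $C$ be a finite direct product of groups $E_k$, acting on each member of a sequence of finite groups $B_n$. Let $K\le\prod B_n$ be generated by finitely many $C$-orbits, and let $\varphi\in\operatorname{Aut}K$ commute with $C$.*

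*Then there are an epimorphism $W\to C$ and a regular automorphism $\psi$ of $W$ of finite order such that the group $G$ in (1) is finitely generated and residually finite, and $R(\Phi)=R(\varphi)$. If $C=\mathbb Z^2$, then $W$ can be taken abelian.*

*Proof.* We first construct a finitely generated residually finite group $W$ that maps onto $C$ and has a regular automorphism of finite order. Taking direct products, it suffices to treat $C=E_k$. The trivial group works for $E_0$.

Suppose $(W,\psi)$ works for $E_k$, with $\psi^N=1$. Choose distinct primes $p,q$ not dividing $N$ and a primitive $pq$-th root of unity $\zeta$. The element $1-\zeta^N$ is a unit of $\mathbb Z[\zeta]$, because the $pq$-th cyclotomic polynomial takes the value $1$ at $1$. Put $W^*=\mathbb Z[\zeta]\wr W$, and extend $\psi$ to the base group by

$$\psi^*\Big(\sum a_w w\Big)=\sum\zeta a_w\psi(w).$$

On the base group, $(\psi^*)^N$ is multiplication by $\zeta^N$, so $1-\psi^*$ is invertible there. Hence $\psi^*$ has finite order and no non-trivial fixed point, and $R(\psi^*)=1$ by Lemma 2.1(c). The group $W^*$ is finitely generated and residually finite. An additive epimorphism $\mathbb Z[\zeta]\to\mathbb Z$ and the epimorphism $W\to E_k$ induce an epimorphism $W^*\to E_{k+1}$. For $k=0$, the group $W^*$ is abelian.

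Now form $G$. It is generated by $W$ and finitely many elements in each copy of $K$. The projection to $W$ separates the elements outside $K^N$ from $1$. The non-trivial elements of $K^N$ are separated from $1$ by the natural maps to the finite groups $B_n^N\rtimes\operatorname{Aut}(B_n^N)$. So $G$ is residually finite. Lemma 2.3(a) gives $R(\Phi)=R(\varphi)$. ∎

## 3. Finite building blocks

Let a finite abelian group $T$ act by automorphisms on a finite group $P$, and let $\varphi\in T$ act as a regular automorphism. We define the *height* of a $T$-invariant subgroup $U\le P$ recursively.

* $U$ has height $0$ if for every $y\in U$ there is $\alpha\in T$ with $L(\alpha(y))=y$.
* $U$ has height at most $h+1$ if $U=U_1U_2$ for $T$-invariant subgroups $U_1,U_2$ of height at most $h$.

Call $(P,T,\varphi)$ *admissible* if $P$ has finite height.

**Lemma 3.1.** *Every finite soluble group $S$ embeds in the group $P$ of an admissible triple.*

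*Proof.* Take a chain $S=S_0\ge\dots\ge S_d=1$ of normal subgroups in which $S_{k-1}/S_k$ is an elementary abelian $p_k$-group. Choose distinct primes $\ell_1,\dots,\ell_d$, different from all the $p_k$, and put $\ell=\ell_1\cdots\ell_d$. Choose a finite field $\mathbb K_k$ of characteristic $p_k$ that contains a primitive $\ell$-th root of unity and whose additive group contains $S_{k-1}/S_k$. Let $\lambda_k\in\mathbb K_k^\times$ have order $\ell_k$.

Starting from trivial $P_0$ and $T_0$, define

$$V_k=\mathbb K_k^{P_{k-1}},\quad P_k=V_k\rtimes P_{k-1}=\mathbb K_k\wr P_{k-1},\quad T_k=T_{k-1}\times\mathbb K_k^\times,\quad \varphi_k=(\varphi_{k-1},\lambda_k).$$

The element $(\tau,c)\in T_k$ acts on $P_{k-1}$ by $\tau$, and it sends $v\in V_k$ to the function $x\mapsto c\,v(\tau^{-1}x)$. This defines an action on $P_k$ by automorphisms. By induction and the Kaloujnine–Krasner theorem, $S/S_k$ embeds in $P_k$. Put $(P,T,\varphi)=(P_d,T_d,\varphi_d)$.

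Since $\varphi^\ell=1$, the map $\varphi$ is diagonalisable on $V_k$. Its $(\ell_1\cdots\ell_{k-1})$-th power acts on $V_k$ as a scalar different from $1$, so $1$ is not an eigenvalue. Hence $\varphi$ is regular on $P$.

Each eigenspace in $V_k$ is $T$-invariant. On the eigenspace for $\nu$, the map $L$ is multiplication by $\nu-1$. The element $(\nu-1)^{-1}\in\mathbb K_k^\times\le T$ shows that this eigenspace has height $0$. So $V_k$ has finite height, and by induction so does $P_k=V_kP_{k-1}$. ∎

## 4. Solving $L(x)=u$ by universal words

### 4.1. The statement

Define

$$D=\mathbb Z\wr\mathbb Z=A\rtimes\langle s\rangle,\qquad Q=\mathbb Z[D]\rtimes D,\qquad C=(\mathbb Z[Q]\rtimes Q)\times\langle\sigma\rangle.$$

Here $A$ is free abelian of countably infinite rank and $\sigma$ has infinite order. Thus $Q=E_3$ is residually finite, and $C=E_4\times E_1$. Let $m\in C$ be the basis element of $\mathbb Z[Q]$ corresponding to $1\in Q$. Fix a basis $t_0,t_1,\dots$ of $A$ and put $\Lambda_0=\langle t_0\rangle$.

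Let $(P,T,\varphi)$ be admissible, and let $\bar Q$ be a quotient of $Q$, possibly $Q$ itself. A *configuration* on $\bar Q$ is a pair of finitely supported functions

$$f:\bar Q\to P,\qquad \eta:\bar Q\to T.$$

It determines an action of $C$ on the group $P^{(\bar Q)}$ of finitely supported functions:

$$(qb)(x)=b(q^{-1}x),\qquad (mb)(x)=\eta(x)\big(b(x)\big),\qquad (\sigma b)(x)=\varphi\big(b(x)\big).$$

The defining relations of $C$ hold because $T$ is abelian.

Let $F$ be the free group on the symbols $cX$ $(c\in C)$, with $C$ permuting this basis by left multiplication. A configuration gives a $C$-equivariant homomorphism

$$\operatorname{ev}:F\to P^{(\bar Q)},\qquad X\mapsto f.$$

For $c=(\sum n_g g)\,q\,\sigma^k$ we have

$$\operatorname{ev}(cX)(x)=\Big(\varphi^k\prod_g\eta(g^{-1}x)^{n_g}\Big)\big(f(q^{-1}x)\big). \tag{2}$$

Evaluation is therefore *local* in the following sense. For each $u\in F$ there is a finite set $\mathcal R\subset Q$ such that $\operatorname{ev}(u)(x)$ is a fixed expression in the values $f(rx)$ and $\eta(rx)$, $r\in\mathcal R$. It is trivial whenever all these $f(rx)$ are trivial.

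Let $\delta(y)$ denote the function with value $y$ at the identity and trivial values elsewhere. For $p\in\Lambda_0$ put

$$z_p=(p^{-1}X)^{-1}\,(mp^{-1}X)\in F.$$

We apply $L$ to functions pointwise.

**Proposition 4.1.** *There is a map $u\mapsto u^\sharp$ from $F$ to $F$ with the following property. For every admissible triple, every finite set $\mathcal E\subset F$ and every finitely supported $f_0:\Lambda_0\to P$, there is a configuration on $Q$ such that*

$$L(\operatorname{ev}u^\sharp)=\operatorname{ev}u\quad(u\in\mathcal E),\qquad \operatorname{ev}z_p=\delta\big(L(f_0(p))\big)\quad(p\in\Lambda_0).$$

The map $u\mapsto u^\sharp$ does not depend on the triple. To achieve this, we store the missing values at unused coordinates of $f$. Doing so creates new equations at those coordinates. However, the stored values lie in subgroups of smaller height, so the process terminates.

### 4.2. Unused coordinates

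Put $\Lambda=\mathbb Z[D]\rtimes A$, so that $Q=\Lambda\rtimes\langle s\rangle$. Multiplication in $\Lambda$ is $(v,h)(v',h')=(v+hv',hh')$. Choose a basis $e_1,e_2,\dots$ of the free $\mathbb Z[A]$-module $\mathbb Z[D]$. For $n\ge1$ and $i\in\{1,2\}$ put

$$\Lambda_n=\langle t_0,\dots,t_n,e_1,\dots,e_n\rangle,\qquad q_{n,i}=(i\,e_n,\,t_n)\in\Lambda_n.$$

Then $\Lambda=\bigcup\Lambda_n$. Let $M_n$ be the monoid generated by $\Lambda_{n-1}$, $q_{n,1}$ and $q_{n,2}$.

**Lemma 4.2.** *The sets $\Lambda_{n-1}$ and $M_nq_{n,i}x$, for $i\in\{1,2\}$ and $x\in\Lambda_{n-1}$, are pairwise disjoint.*

*Proof.* It suffices to show that a product $x_0q_{n,i_1}x_1\cdots q_{n,i_k}x_k$, with $x_j=(v_j,h_j)\in\Lambda_{n-1}$, determines all its factors. Put $g_j=h_0\cdots h_{j-1}$, with $g_0=1$. The product equals

$$\Big(\sum_{j=0}^k t_n^jg_jv_j+\sum_{j=1}^k i_j\,t_n^{j-1}g_je_n,\ \ t_n^kg_{k+1}\Big).$$

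No $g_j$ or $v_j$ involves $t_n$ or $e_n$. So the second component determines $k$ and $g_{k+1}$. The coefficient of $e_n$, split by degree in $t_n$, determines $i_j$ and $g_j$ for $1\le j\le k$, and hence all the $h_j$. The remaining terms, split in the same way, determine the $v_j$. ∎

### 4.3. The words

Until the end of this section, configurations are on $Q$ and $f$ is supported in $\Lambda$. Specifying $\eta$ amounts to specifying the functions

$$\eta_j:\Lambda\to T,\qquad \eta_j(x)=\eta(s^jx)\qquad(j\in\mathbb Z),$$

which we call *multipliers*. On functions supported in $\Lambda$, the element $m_j=s^{-j}ms^j$ acts pointwise through $\eta_j$.

We say that $m_0=m$ and $\eta_0$ have *level* $0$. Relabel the remaining $m_j$ bijectively as $a_n,b_{n,1},b_{n,2}$ $(n\ge1)$. Call the corresponding multipliers $\alpha_n,\beta_{n,1},\beta_{n,2}$. These elements and multipliers have *level* $n$.

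Let $C_n\le C$ be generated by $\Lambda_n$, $\sigma$ and the $m_j$ of level at most $n$. Put $F_n=\langle cX:c\in C_n\rangle$ and $F^\circ=\bigcup F_n$. Since $C=(\bigcup C_n)\rtimes\langle s\rangle$, the group $F$ is the free product of the subgroups $s^jF^\circ$.

For $u\in F^\circ$, the function $\operatorname{ev}u$ is supported in $\Lambda$. Formula (2) gives the following more precise form of locality.

> $(*)$ For $u\in F_n$ and $x\in\Lambda$, the value $\operatorname{ev}(u)(x)$ is a fixed expression in the values of $f$, and of the multipliers of level at most $n$, at points $rx$ with $r\in\Lambda_n$. It is trivial if $f$ is trivial on $\Lambda_nx$.

Enumerate $F^\circ$ as $u_1,u_2,\dots$, allowing repetitions, so that $u_n\in F_{n-1}$. Define

$$w_n=(a_nu_n)\cdot q_{n,1}^{-1}\big(X^{-1}\cdot b_{n,1}X\big)\cdot q_{n,2}^{-1}\big(X^{-1}\cdot b_{n,2}X\big)\in F_n.$$

Explicitly, for $x\in\Lambda$,

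$$\operatorname{ev}(w_n)(x)=\alpha_n(x)\big(\operatorname{ev}(u_n)(x)\big)\cdot d_1(q_{n,1}x)\cdot d_2(q_{n,2}x), \tag{3}$$

where $d_i(z)=f(z)^{-1}\,\beta_{n,i}(z)\big(f(z)\big)$. We want to satisfy the equations

$$L(\operatorname{ev}w_n)=\operatorname{ev}u_n. \tag{$\mathrm E_n$}$$

Let $U\le P$ be $T$-invariant. An *$n$-solution over $U$* is a configuration such that:

* $f$ takes values in $U$;
* $f$ and the multipliers of level at most $n$ are supported in $\Lambda_n$, and all other multipliers are trivial;
* $(\mathrm E_1),\dots,(\mathrm E_n)$ hold.

**Lemma 4.3.** *Let $n\ge1$, and let $U$ have finite height. Every $(n-1)$-solution over $U$ can be extended to an $n$-solution over $U$ in such a way that:*

(i) *$f$ and the multipliers of level less than $n$ are unchanged on $\Lambda_{n-1}$, and $\eta_0$ is unchanged everywhere;*

(ii) *$f$ and all multipliers are supported in $M_n$, and $\beta_{n,i}$ is supported in $q_{n,i}M_n$.*

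*Proof.* We use induction on $n$ and, for fixed $n$, induction on the height of $U$. Write $M=M_n$ and $q_i=q_{n,i}$. Let $g=\operatorname{ev}u_n$ in the given configuration, and let $\Sigma$ be its support. Then $g$ takes values in $U$. By $(*)$, the set $\Sigma$ is a finite subset of $\Lambda_{n-1}$.

Suppose $U$ has height $0$. For $x\in\Sigma$ choose $\alpha_n(x)\in T$ with $L\big(\alpha_n(x)(g(x))\big)=g(x)$, and change nothing else. Then $d_1$ and $d_2$ are trivial, and (3) gives $(\mathrm E_n)$. The earlier equations do not involve $\alpha_n$.

Otherwise $U=U_1U_2$, where $U_1,U_2$ have smaller height. The map $L$ is bijective on $U$, $U_1$ and $U_2$. So for each $x\in\Sigma$ there are $y_{x,i}\in U_i$ with

$$L^{-1}(g(x))=g(x)\,L(y_{x,1})\,L(y_{x,2}). \tag{4}$$

The function $\delta(y_{x,i})$, with all multipliers trivial, is a $0$-solution over $U_i$. By the induction on $n$, it extends step by step to an $(n-1)$-solution over $U_i$. By the induction on height, this extends to an $n$-solution $\mathcal S_{x,i}$ satisfying (ii). In $\mathcal S_{x,i}$ we have $f(1)=y_{x,i}$, and $\eta_0$ is trivial.

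We define the new configuration as follows.

1. On $\Lambda_{n-1}$, keep the given functions.
2. On each set $Mq_ix$ with $x\in\Sigma$, place the right translate of $\mathcal S_{x,i}$. That is, $f$ and each multiplier take at $zq_ix$ the value they take at $z$ in $\mathcal S_{x,i}$.
3. Make all functions trivial elsewhere.
4. Finally, set $\beta_{n,i}(q_ix)=\varphi$ for $x\in\Sigma$ and $i=1,2$.

By Lemma 4.2 this is well defined. All supports are finite, $f$ takes values in $U$, and (i) and (ii) hold. More precisely, if $\Pi$ is the union of the sets in step 2, then

$$\operatorname{supp}\beta_{n,j}\subset q_j(\Sigma\cup\Pi)\qquad(j=1,2). \tag{5}$$

Each set used in steps 1–3 is invariant under left multiplication by $\Lambda_{n-1}$. By $(*)$, a word in $F_{n-1}$ is evaluated separately on each of these sets, and step 4 does not affect it. So $(\mathrm E_1),\dots,(\mathrm E_{n-1})$ hold. Likewise, $\operatorname{ev}u_n$ equals $g$ on $\Lambda_{n-1}$, equals the translate of its value in $\mathcal S_{x,i}$ on $Mq_ix$, and is trivial elsewhere.

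It remains to check $(\mathrm E_n)$ at each point of $\Lambda$.

*At $x\in\Sigma$.* Here $\alpha_n(x)=1$ and $d_i(q_ix)=L(y_{x,i})$. The equation follows from (3) and (4).

*At $zq_ix$, with $z\in M$ and $x\in\Sigma$.* The points $q_jzq_ix$ occurring in (3) lie in the same set $Mq_ix$. They differ from $q_ix$, since $q_jz\ne1$, so step 4 did not change them. The equation is thus the translate of $(\mathrm E_n)$ for $\mathcal S_{x,i}$ at $z$.

*At $z\notin\Sigma\cup\Pi$.* Here $\operatorname{ev}(u_n)(z)=1$, and $d_j(q_jz)=1$ by (5). So both sides are trivial. ∎

### 4.4. Proof of Proposition 4.1

Let $u\in F$. For each of the finitely many free factors $s^jF^\circ$ occurring in $u$, write the projection of $u$ to that factor as $s^ju_{n(j)}$, with $n(j)$ minimal. Put

$$u^\sharp=\prod_j s^jw_{n(j)}.$$

Evaluations of elements of different free factors are supported in different cosets $s^j\Lambda$. Hence $\operatorname{ev}u=\prod_j s^j\operatorname{ev}u_{n(j)}$, and the equations $(\mathrm E_{n(j)})$ imply $L(\operatorname{ev}u^\sharp)=\operatorname{ev}u$.

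Given $\mathcal E$ and $f_0$, start from the $0$-solution over $P$ with $f=f_0$ and $\eta_0=\delta(\varphi)$. Apply Lemma 4.3 repeatedly, until the finitely many equations needed for $\mathcal E$ hold.

By (i), we still have $f|_{\Lambda_0}=f_0$ and $\eta_0=\delta(\varphi)$. For $x\in\Lambda$,

$$\operatorname{ev}(z_p)(x)=f(px)^{-1}\,\eta_0(x)\big(f(px)\big).$$

This equals $L(f_0(p))$ at $x=1$ and is trivial elsewhere. ∎

## 5. The embeddings in Theorem A

**Lemma 5.1.** *Given a configuration on $Q$ and finitely many words in $F$, there are a finite quotient $\pi:Q\to\bar Q$ and a configuration on $\bar Q$ with the following property. Every equation of the form $L(\operatorname{ev}w)=\operatorname{ev}u$ or $\operatorname{ev}u=\delta(y)$ satisfied by these words on $Q$ is also satisfied on $\bar Q$.*

*Proof.* Choose a finite set $\mathcal R\ni1$ witnessing locality for all the given words. Choose a finite set $\Sigma\ni1$ containing the supports of $f$ and $\eta$, and put $\Omega=\mathcal R^{-1}\Sigma$. Since $Q$ is residually finite, there is a finite quotient map $\pi$ that is injective on $\mathcal R\Omega$. Transport $f$ and $\eta$ to $\pi(\Sigma)$, and make them trivial elsewhere.

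For $x\in\Omega$ and $r\in\mathcal R$, the new functions take at $\pi(rx)$ the values that the old ones take at $rx$. So each given word has the same value at $\pi(x)$ as at $x$. The evaluations are trivial outside $\pi(\Omega)$ and $\Omega$ respectively. ∎

**Proof of the "if" statement in Theorem A(1).** Choose normal subgroups $H=H_0\ge H_1\ge\cdots$ with trivial intersection and finite soluble quotients. By Lemma 3.1 there are admissible triples $(P_n,T_n,\varphi_n)$ and homomorphisms $\theta_n:H\to P_n$ with kernel $H_n$.

We first choose finite sets $Y_n\subset H_{n-1}$ whose union generates $H$. Enumerate $H$ as $h_1,h_2,\dots$. Assume inductively that $H=\langle Y_1,\dots,Y_{n-1}\rangle H_{n-1}$, and write $h_n=gh$ accordingly. Let $Y_n$ consist of $h$ and a transversal to $H_n$ in $H_{n-1}$. Let $Y$ be the disjoint union of the $Y_n$. Note that $\theta_n(Y_k)=\{1\}$ for $k>n$.

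Enumerate $F$ as $v_1,v_2,\dots$. We construct recursively elements $p_y\in\Lambda_0$ for $y\in Y_n$, a finite quotient $\pi_n:Q\to Q_n$, and a configuration on $Q_n$ for the $n$-th triple.

At stage $n$, choose the elements $p_y$ $(y\in Y_n)$ in the infinite group

$$\Lambda_0\cap\ker\pi_1\cap\dots\cap\ker\pi_{n-1},$$

so that they are distinct, non-trivial, and different from all earlier choices. Put $f_0(p_y)=L^{-1}(\theta_n(y))$ for $y\in Y_1\sqcup\dots\sqcup Y_n$, and let $f_0$ be trivial elsewhere. In particular $f_0(1)=1$. Proposition 4.1 and Lemma 5.1 give $\pi_n$ and a configuration on $Q_n$ whose evaluation map satisfies

$$L(\operatorname{ev}_nv_i^\sharp)=\operatorname{ev}_nv_i\qquad(i\le n), \tag{6}$$

$$\operatorname{ev}_nz_{p_y}=\delta(\theta_n(y))\qquad(y\in Y_1\sqcup\dots\sqcup Y_n), \tag{7}$$

and $\operatorname{ev}_nz_1=1$.

In fact (7) holds for every $y\in Y$. If $y\in Y_k$ with $k>n$, then $\pi_n(p_y)=1$, so

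$$\operatorname{ev}_nz_{p_y}=\operatorname{ev}_nz_1=1=\delta(\theta_n(y)).$$

Put $B_n=P_n^{Q_n}$, and let $K\le\prod B_n$ be the image of $F$ under $(\operatorname{ev}_n)_n$. It is generated by one $C$-orbit. By (7), it contains the image of the injective homomorphism $h\mapsto(\delta(\theta_n(h)))_n$ defined on $H$.

The central element $\sigma\in C$ induces a regular automorphism on every $B_n$. By (6), every element of $K$ agrees with an element of $L_\sigma(K)$ in all but finitely many coordinates. So $\sigma$ has Reidemeister number $1$ on $K/K_0$, and hence on $K$ by Lemma 2.2.

Lemma 2.4 now gives a finitely generated residually finite group $G\ge K\ge H$ with an automorphism $\Phi$ such that $R(\Phi)=1$. ∎

**Proof of the "if" statement in Theorem A(2).** Let $J$ be a residually (finite soluble) normal subgroup of finite index in $H$, and put $W=H/J$. By part 1, $J$ embeds in a finitely generated residually finite group $G_0$ with an automorphism of Reidemeister number $1$.

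Let $\varphi$ be the coordinatewise extension of this automorphism to $K=G_0^W$. It has Reidemeister number $1$ and commutes with the permutation action of $W$. Moreover $H$ embeds in $J\wr W\le K\rtimes W$. The group $K^{|W|}\rtimes W$ of Lemma 2.3(b) contains $K\rtimes W$. It is finitely generated and residually finite, and it has an automorphism with finite Reidemeister number. ∎

## 6. Proof of Theorem B

Let $\mathcal O=\mathbb Z[\lambda]$, where $\lambda^2=\lambda+1$. Multiplication by $\lambda$ is the Fibonacci automorphism of $\mathcal O\cong\mathbb Z^2$. Define the additive map $\tau:\mathcal O\to\mathbb Z$ by $\tau(a+b\lambda)=a$.

Let $k$ be $0$ or an odd integer at least $3$. Let $\mathcal H_k$ be the group of triples $(x,y,z)$, where $x,y:\mathbb Z/k\mathbb Z\to\mathcal O/k\mathcal O$ are finitely supported and $z\in\mathbb Z/k\mathbb Z$. The product is

$$(x,y,z)(x',y',z')=\Big(x+x',\ y+y',\ z+z'+\sum_i\tau(x_iy'_i)\Big).$$

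This group is nilpotent of class two. It has two commuting automorphisms: the shift $s$ of the indices, and

$$\varphi(x,y,z)=(\lambda x,\,-\lambda^{-1}y,\,-z).$$

Both $\lambda-1=\lambda^{-1}$ and $-\lambda^{-1}-1=-\lambda$ are units. So $\varphi$ is regular on $\mathcal H_k$ for odd $k$. It is also regular on $\mathcal H_0/Z$, where $Z=\{(0,0,z)\}\cong\mathbb Z$. Since $\varphi$ inverts $Z$, Lemma 2.1(c) shows that $\varphi$ has Reidemeister number $2$ on $\mathcal H_0$.

Define a map $r_k:\mathcal H_0\to\mathcal H_k$ by summing the coordinates of $x$ and $y$ over residue classes and then reducing everything modulo $k$. It commutes with $s$ and $\varphi$. For fixed $g,h\in\mathcal H_0$ and all large $k$, we have $r_k(gh)=r_k(g)r_k(h)$, and $r_k(g)\ne1$ if $g\ne1$. Hence $r=(r_k)$ induces an embedding

$$\mathcal H_0\hookrightarrow\prod\mathcal H_k\Big/\bigoplus\mathcal H_k\qquad(k\ge3\text{ odd}).$$

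For $i\in\mathbb Z$ and $\xi\in\mathcal O$, let $\xi_{(i)}$ be the function with value $\xi$ at $i$ and $0$ elsewhere. Let $K\le\prod\mathcal H_k$ be generated by all the elements

$$a_i(\xi)=r(\xi_{(i)},0,0),\qquad b_i(\xi)=r(0,\xi_{(i)},0).$$

Put $K_0=K\cap\bigoplus\mathcal H_k$. The displayed triples generate $\mathcal H_0$, so $K/K_0\cong\mathcal H_0$ equivariantly. Lemma 2.2 gives $R(\varphi|_K)=2$.

The group $\mathbb Z^2$ acts on $K$ through $s$ and $\varphi$. The orbits of $a_0(1)$ and $b_0(1)$ generate $K$, because both $\{1,\lambda\}$ and $\{1,-\lambda^{-1}\}$ span $\mathcal O$. Lemma 2.4 gives a finitely generated residually finite group $G=K^N\rtimes W$, with $W$ abelian, and an automorphism $\Phi$ with $R(\Phi)=2$. The derived length of $G$ is at most $3$.

Put $c=[a_0(1),b_0(1)]=r(0,0,1)$ and $J=K_0\langle c\rangle$. Then $J$ is the preimage of $Z$ in $K$. For $e\ge1$, the commutator $[a_e(1),b_0(1)]$ is non-trivial only in coordinates $k$ dividing $e$, so it lies in $K_0$.

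Let $G\to\bar G$ be a finite quotient with $\Phi$-invariant kernel. Fix one of the $N$ copies of $K$. Some element of $W$ acts on it as $s$, and a power of that element, say the $e$-th with $e\ge1$, has trivial image in $\bar G$. Thus $a_0(1)$ and $a_e(1)$ have the same image. It follows that $c$ has the same image as $[a_e(1),b_0(1)]\in K_0$.

Consequently $J^N$ and $K_0^N$ have the same image $\bar J$ in $\bar G$. By Lemmas 2.2 and 2.3, $\Phi$ has Reidemeister number $1$ on $K_0^N$ and on $G/J^N=(K/J)^N\rtimes W$. The induced automorphisms of the finite groups $\bar J$ and $\bar G/\bar J$ are therefore regular. By Lemma 2.1(c), the Reidemeister number on $\bar G$ is $1$.

Finally, suppose that an automorphism has finite Reidemeister number. By [T23, Lemma 6] (see also [T25, §1]), it satisfies TBFT$_f$ if and only if some equivariant epimorphism onto a finite group induces a bijection of twisted conjugacy classes. No such epimorphism exists for $\Phi$. ∎

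## 7. Proof of Theorem C

**Part 1.** We use the following theorem of Guralnick and Navarro [GN, Theorem B(a)]: *if $J$ is a normal subgroup of a finite group $\Gamma$, and all elements of some coset of $J$ are conjugate in $\Gamma$, then $J$ is soluble.*

Among the characteristic subgroups of finite index in $G$, choose $G_1$ so that the Reidemeister number on $G/G_1$ is maximal. This is possible because these numbers are bounded by $R(\varphi)$. If $R(\varphi)=1$, take $G_1=G$.

Let $G_2\le G_1$ be characteristic of finite index in $G$. By maximality, the map $G/G_2\to G/G_1$ is a bijection on twisted conjugacy classes. So $J=G_1/G_2$ lies in the class of the identity.

Let $\bar\varphi$ be the induced automorphism of $G/G_2$. In the finite group $(G/G_2)\rtimes\langle\bar\varphi\rangle$ we have $x^{-1}\bar\varphi x=L(x)\bar\varphi$. Hence every element of $J\bar\varphi$ is conjugate to $\bar\varphi$, and $J$ is soluble. Since $G$ is finitely generated, every subgroup of finite index in $G_1$ contains such a $G_2$. This proves part 1.

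If $G$ is also residually finite, then $G_1$ and all its subgroups are residually (finite soluble). This gives both "only if" statements and completes the proof of Theorem A.

**Part 2.** The argument is a count of commuting pairs, as in Shintani descent. We use Jabara's lemma ([Ja]; see [T23, Lemma 3]): *an automorphism of a finitely generated residually finite group with finite Reidemeister number has finitely many fixed points.*

Let $\Gamma=G\rtimes\langle t\rangle$, where $t$ has infinite order and $tgt^{-1}=\varphi(g)$. The number of $G$-conjugacy classes in $Gt^k$ is $R(\varphi^k)$. For $y=gt^n$, the centraliser $C_G(y)$ is the fixed subgroup of $\iota_g\varphi^n$, so it is finite.

Let $\Omega$ be the finite set of $G$-classes in $Gt^n$. The group $\Gamma/G$ acts on $\Omega$ by conjugation. The element $t^n$ acts trivially, because each $y\in Gt^n$ centralises itself.

Fix $d\mid n$. Let $G$ act by conjugation on the commuting pairs $(x,y)\in Gt^d\times Gt^n$, and put

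$$S=\sum_{\text{orbits }[x,y]}\frac1{|C_G(x)\cap C_G(y)|}.$$

We compute $S$ in two ways. Both use the fact that when a finite group $E$ acts on a set of size $|E|$, the reciprocals of the stabiliser orders, one for each orbit, sum to $1$.

First group the terms by the class of $y$. Some $x\in Gt^d$ commutes with $y$ exactly when the class of $y$ is fixed by $t^d$. In that case these elements $x$ form a coset of $C_G(y)$. So $S$ is the number of fixed points of $t^d$ on $\Omega$.

Next group the terms by the class of $x$. The group $C_G(x)\le C_G(x^{n/d})$ is finite, and the possible elements $y$ form the coset $C_G(x)x^{n/d}$. So $S=R(\varphi^d)$.

Thus $R(\varphi^d)$ is the number of fixed points of $t^d$ on $\Omega$, for every $d\mid n$. By Möbius inversion, $\sum_{d\mid n}\mu(d)R(\varphi^{n/d})$ counts the points of $\Omega$ whose $t$-orbit has length exactly $n$. This number is divisible by $n$. ∎
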